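# A polycyclic group that is not Hilbert–Schmidt stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a group $\mathbb Z^{16}\rtimes\mathbb Z^7$ that is not Hilbert–Schmidt stable, and commuting toral automorphisms whose periodic measures are not dense. This settles negatively the stability problems of Levit and Vigdorovich for polycyclic groups and for finitely generated metabelian groups. Both results follow from a uniform non-concentration theorem for invariant measures of irreducible algebraic actions of rank at least seven, which needs no entropy hypothesis. The same theorem shows that, for seven independent multiplications of the circle, limits of long periodic orbits have no atoms. The main tool is a Diophantine counting theorem whose number of exceptional scales is polynomial in the dimension.

## 1. Introduction

Let $\|A\|_{\rm HS}=(q^{-1}\operatorname{Tr}A^*A)^{1/2}$ on $q\times q$ matrices. A group $G$ is *Hilbert–Schmidt stable* if, whenever maps $\varphi_q:G\to U(q)$ satisfy
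$$\|\varphi_q(xy)-\varphi_q(x)\varphi_q(y)\|_{\rm HS}\to0\qquad(x,y\in G),$$
there are homomorphisms $\psi_q:G\to U(q)$ with $\|\varphi_q(x)-\psi_q(x)\|_{\rm HS}\to0$ for all $x$. A *periodic measure* of an action is a finitely supported invariant probability measure. Limits of measures are weak-$*$ limits.

### Previous results

Hadwin and Shulman [HS] characterized stability of amenable groups in terms of traces. Levit and Vigdorovich [LV] proved stability for finitely generated virtually nilpotent groups and for many metabelian groups. The nilpotent case is also due to Eckhardt and Shulman [ES].

Levit and Vigdorovich showed that all virtually polycyclic groups are stable if and only if periodic measures are dense for every abelian group of toral automorphisms. They left both statements open. They also asked whether all finitely generated metabelian groups are stable [LV, Question 5].

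Extending work of Marcus [M], Yaari [Y] proved density of periodic measures for every single toral automorphism, and stability for every finitely generated group $A\rtimes\mathbb Z$ with $A$ abelian. Eckhardt [E] found finitely generated residually finite solvable groups that are not stable. Those groups are neither polycyclic nor metabelian.

In higher rank, the known measure classification theorems assume positive entropy [R, J, EL]. Einsiedler and Fish [EFi] removed this assumption for certain large multiplicative semigroups, which are never finitely generated. Long periodic orbits of $\times2,\times3$ become dense [BLMV], but the experiments in [DH] raise the possibility that their limit measures have atoms.

### New results

**Theorem A.** *Let $K\subset\mathbb C$ be a number field. Let $\Gamma\le\mathcal O_K^\times$ be free abelian of rank at least $7$, with $|g|=1$ for all $g\in\Gamma$. Then the polycyclic metabelian group $G=\mathcal O_K\rtimes\Gamma$ is not Hilbert–Schmidt stable. More precisely, there are maps $\varphi_q:G\to U(q)$ such that:*

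1. *$\|\varphi_q(xy)-\varphi_q(x)\varphi_q(y)\|_{\rm op}=O_{x,y}(1/q)$;*
2. *there are no representations $\psi_q:G\to U(N_q)$, with $q\le N_q=O(q)$, whose upper left $q\times q$ corners $\psi'_q$ satisfy $\|\psi'_q(x)-\varphi_q(x)\|_{\rm HS}\to0$ for all $x$.*

*There is an example of the form $\mathbb Z^{16}\rtimes\mathbb Z^7$.*

Polycyclic groups are stable in permutations [BLT, Corollary 8.2]. Thus permutation stability does not imply Hilbert–Schmidt stability, even for finitely presented amenable groups.

**Theorem B.** *Let $\Gamma\le \mathrm{GL}_k(\mathbb Z)$ be abelian of rank at least $7$ and irreducible on $\mathbb Q^k$. Let $W\subset\mathbb R^k$ be the space of vectors with bounded orbit.*

1. *Every limit of periodic measures on $\mathbb T^k$ gives mass zero to the image of $W\setminus\{0\}$. In particular, if $W\neq0$, periodic measures are not dense among the invariant probability measures. This happens for an action of $\mathbb Z^7$ on $\mathbb T^{16}$.*
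2. *Every limit of uniform measures on finite orbits whose sizes tend to infinity is non-atomic.*

Write $\|x\|$ for the distance from $x\in\mathbb T$ to $0$, and $\mathbf e(t)=e^{2\pi it}$.

**Theorem C.** *Let $a_1,\dots,a_7\ge2$ be multiplicatively independent integers. Let $\mathcal M$ be the set of probability measures on $\mathbb T$ invariant under every $\times a_i$. Then*
$$\lim_{\rho\to0}\ \sup_{\nu\in\mathcal M}\ (\nu\times\nu)\{(x,y):0<\|x-y\|\le\rho\}=0 .$$
*Consequently:*

1. *The non-atomic measures form a closed subset of $\mathcal M$. Limits of uniform periodic measures whose support sizes tend to infinity are non-atomic.*
2. *The ergodic measures are not dense, so $\mathcal M$ is not the Poulsen simplex.*
3. *There is $c>0$ such that, for all large $q$ coprime to $a_1\cdots a_7$ and all $b$ coprime to $q$, the group $H=\langle a_1,\dots,a_7\rangle\le(\mathbb Z/q)^\times$ satisfies*
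$$\Big|\sum_{h\in H}\mathbf e(bh/q)\Big|\le(1-c)|H|.$$

The ranks $2,\dots,6$, and in particular $\times2,\times3$, are not settled here.

### Method

Suppose an orbit of a rank $d$ action comes within about $e^{-r}$ of a bounded part of $W$. One such visit accounts for $O(r^d)$ group elements. We show that a box of side $\ell r$ in the group contains only $O(\ell)$ visits, except at $O(\ell^5\log 2\ell)$ dyadic scales $r$. At all other scales the visits have mass $O(\ell^{1-d})$. For $d\ge7$ these bounds can be summed over all scales.

The polynomial bound on the number of exceptions is essential. The interval form of the Subspace Theorem, due to Evertse and Ferretti [EF], is exponential in the dimension and treats fixed weights (see [St] for sets of weights). We use their language of twisted heights, and an auxiliary polynomial in the style of Schmidt and of Faltings–Wüstholz [FW]. The new step replaces the passage to exterior powers by a degeneration of the flag of successive minima to a flag with a single parameter. The use of Subspace Theorem methods for algebraic actions goes back to Schmidt and Ward [SW].

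## 2. Notation and quoted results

Fix a number field $K$ and a finite set $S$ of places containing the archimedean ones. Put $\kappa=|S|$. In Sections 2 and 3, implied constants depend only on $K$ and $S$.

Let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and put $\sigma_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]\le1$. Then $\sum_{v\mid\infty}\sigma_v=1$, and $\sum_v\sigma_v\log|\xi|_v=0$ for $\xi\in K^\times$. The heights of a number and of a nonzero vector are
$$h(\xi)=\sum_v\sigma_v\log\max(1,|\xi|_v),\qquad h(w)=\sum_v\sigma_v\log\max_i|w_i|_v .$$
Write $[t]_v=t$ if $v$ is archimedean and $[t]_v=1$ otherwise.

The ring $\mathcal O_S$ of $S$-integers is a cocompact lattice in $K_S=\prod_{v\in S}K_v$. For $u\in K_S$ put
$$\mathrm N(u)=\prod_{v\in S}|u_v|_v^{\sigma_v}.$$
This function is continuous and invariant under $\mathcal O_S^\times$.

We use three published results.

**Siegel's lemma** [BG, Lemma 2.9.1]. Consider at most $M/2$ homogeneous linear equations in $M$ unknowns, with integer coefficients bounded by $A\ge1$. They have a nonzero integer solution with entries bounded by $MA$.

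**Minkowski's second theorem over $K$** [BV, Theorem 3]. For each place $v$ let $A_v\in\mathrm{GL}_n(\mathbb Z)$ and $t_{1v},\dots,t_{nv}\in\mathbb R$, with $A_v=I$ and $t_{iv}=0$ for $v\notin S$. Then $K^n$ has a basis $y_1,\dots,y_n$ with
$$\sum_j\sum_v\sigma_v\log\max_i\big(|(A_vy_j)_i|_v\,e^{t_{iv}}\big)\le\sum_v\sigma_v\sum_it_{iv}+O(n).$$
This is the cited theorem applied to the adelic box $|(A_vy)_i|_v\le e^{-t_{iv}}$. The error term absorbs the volume normalization and the rounding of radii at the finite places of $S$.

For a polynomial $f$, let $\|f\|_1$ be the sum of the absolute values of its coefficients. Its *index* at a point, with respect to $(d_1,\dots,d_m)$, is the least value of $\sum_k i_k/d_k$ among the derivatives $\partial_1^{i_1}\cdots\partial_m^{i_m}f$ that do not vanish there.

**Evertse's version of Roth's lemma** [Ev, Theorem 3, with $\varepsilon=1$]. Let $m\ge2$, and let $d_1,\dots,d_m$ be positive integers with $d_k/d_{k+1}\ge2m^3$. Let $0\ne f\in\mathbb Z[Y_1,\dots,Y_m]$ have degree at most $d_k$ in $Y_k$. Suppose that $\xi_1,\dots,\xi_m$ are algebraic and
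$$d_k\,h(\xi_k)>(3m^3)^m\big(d_1+\dots+d_m+\log\|f\|_1\big)\quad\text{for all }k.$$
Then $f$ has index less than $1$ at $(\xi_1,\dots,\xi_m)$.

## 3. There are few exceptional scales

For an integer $n\ge2$ and a real $r\ge1$, put
$$\Omega(n,r)=\Big\{u\in K_S:\ \mathrm N(u)\le e^{-r},\quad \big|\log|u_v|_v\big|\le\frac{nr}{16\kappa^2}\ \text{ for all }v\in S\Big\}.$$
Call $r$ *$n$-exceptional* if some coset of $\mathcal O_S$ has more than $n$ points in $\Omega(n,r)$. The coset may depend on $r$.

**Theorem D.** *Only $O(n^5\log n)$ of the numbers $r=1,2,4,8,\dots$ are $n$-exceptional.*

### 3.1. Successive minima at one scale

In §§3.1–3.2, fix an $n$-exceptional $r\ge C_0\log n$, where $C_0=C_0(K,S)$ is large. Choose distinct $u_0,\dots,u_n\in\Omega(n,r)$ in one coset of $\mathcal O_S$. Define
$$c_{iv}=\begin{cases}\log|u_{iv}|_v-\log\mathrm N(u_i)&v\text{ archimedean},\\ \log|u_{iv}|_v&v\in S\text{ finite},\\0&v\notin S.\end{cases}$$
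Then
$$\sum_v\sigma_vc_{iv}=0,\qquad |c_{iv}|\le\frac{nr}{8\kappa},\qquad |u_{iv}|_v\le[e^{-r}]_v\,e^{c_{iv}}\quad(v\in S).\tag{1}$$

Let $E$ be the $n$-dimensional $K$-space of linear forms $y=\sum_{i=0}^ny(i)X_i$ with $\sum_iy(i)=0$. We also regard $E$ as a subspace of $K^{n+1}$. For $y\ne0$ put
$$\|y\|_v=\max_i|y(i)|_v\,e^{c_{iv}},\qquad h_c(y)=\sum_v\sigma_v\log\|y\|_v .$$
Put $F_0=0$. Inductively, let $y_j$ minimize $h_c$ on $E\setminus F_{j-1}$, and put
$$F_j=\operatorname{span}(y_1,\dots,y_j),\qquad\lambda_j=h_c(y_j).$$
The minima exist by Northcott's theorem, since $h_c$ is invariant under scaling and $h_c-h$ is bounded.

The *standard basis* of $E$ is $x_i=X_i-X_0$, $1\le i\le n$. For each $v$ choose an index $i(v)$ minimizing $c_{iv}$, with $i(v)=0$ for $v\notin S$. The *$v$-basis* is
$$x_i^v=X_i-X_{i(v)}\qquad(i\ne i(v)).$$
The coordinates of $y$ in the $v$-basis are the $y(i)$ with $i\ne i(v)$. The changes between these bases lie in $\mathrm{GL}_n(\mathbb Z)$. Put $b_v=\sum_{i\ne i(v)}c_{iv}$. By (1),
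$$b:=\sum_v\sigma_vb_v=-\sum_v\sigma_v\min_ic_{iv}\le nr/8.\tag{2}$$

**Lemma 1.**

(a) $0\le\lambda_1\le\dots\le\lambda_n\le nr/8$.

(b) $\sum_j\lambda_j=b+O(n\log n)$.

(c) *Write $x_i^v=\sum_jg^v_{ij}y_j$. There are numbers $B_{jv}>0$, equal to $1$ for almost all $v$, such that*
$$|g^v_{ij}|_v\le e^{c_{iv}}B_{jv},\qquad\sum_v\sigma_v\log B_{jv}=-\lambda_j+O(n\log n).$$

*Proof.* (a) The product formula for one nonzero coordinate of $y$, together with (1), gives $h_c(y)\ge0$. Also $h_c(x_i)\le nr/8$ for every $i$, by (1).

(b) By the choice of $i(v)$,
$$\|y\|_v\le[n]_v\max_{i\ne i(v)}|y(i)|_v\,e^{c_{iv}}.$$
So Minkowski's theorem gives the upper bound. Up to sign, $\mathfrak d=\det(y_j(i))_{j,\,i\ne i(v)}\neq0$ is independent of $v$. It satisfies
$$|\mathfrak d|_v\le[n!]_v\,e^{-b_v}\prod_j\|y_j\|_v .$$
The product formula gives the lower bound.

(c) By Cramer's rule, the first inequality holds with
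$$B_{jv}=[n!]_v\,|\mathfrak d|_v^{-1}e^{-b_v}\prod_{j'\ne j}\|y_{j'}\|_v .$$
The second assertion follows from (b). ∎

The next lemma finds a gap in the minima at a subspace of large height. Its proof is modelled on the description of exceptional subspaces in [EF]. Plücker coordinates are taken in the standard basis.

**Lemma 2.** *There is $1\le s<n$ such that $\lambda_{s+1}-\lambda_s\ge r/(4n)$, and some ratio of two nonzero Plücker coordinates of $F_s$ has height at least $r/(4n^2)$.*

*Proof.* The vector $\gamma=(u_i-u_0)_{i=0}^n\in\mathcal O_S^{n+1}$ has distinct coordinates. For $y\in E$ and $v\in S$ we have $y\cdot\gamma=\sum_iy(i)u_{iv}$ in $K_v$. Using (1) for $v\in S$ and integrality for $v\notin S$, we get
$$|y\cdot\gamma|_v\le[(n+1)e^{-r}]_v\,\|y\|_v\quad\text{for all }v.$$
By the product formula, $h_c(y)\le r/2$ forces $y\cdot\gamma=0$. Since $x_1\cdot\gamma\ne0$, we have $\lambda_n>r/2$. On the other hand, (2) and Lemma 1(b) give $\lambda_1\le r/4$. Hence there is $s<n$ with
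$$\lambda_s\le r/2,\qquad\lambda_{s+1}-\lambda_s\ge r/(4n).$$
In particular, $\gamma$ lies in the annihilator $F_s^\perp\subset K^{n+1}$.

Suppose all the Plücker ratios have height less than $r/(4n^2)$. By Cramer's rule, $F_s^\perp$ is spanned by $(1,\dots,1)$ and by vectors $(0,w_1,\dots,w_n)$ whose nonzero entries are such ratios, up to sign. Each of these spanning vectors $w$ has $h(w)<r/(4n)$.

For $j\le s$, the coordinatewise product $w*y_j$ lies in $E$, because $w\cdot y_j=0$. If it is nonzero, then
$$h_c(w*y_j)\le h(w)+\lambda_s<\lambda_{s+1}.$$
So $w*y_j\in F_s$. By linearity, $\gamma*F_s\subset F_s$. Multiplication by $\gamma$ is diagonal with distinct eigenvalues, so its nonzero invariant subspace $F_s$ contains some $X_i$. This contradicts $F_s\subset E$. ∎

### 3.2. Degenerating the flag

A *weighting* assigns a real weight to each variable $x_i$, and additively to monomials. The *initial form* $\overline P$ of a nonzero polynomial $P$ is the sum of its terms of largest weight. We call that largest weight the weight of $P$.

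For every weighting there is a basis $z_1,\dots,z_n$ of $E$ such that $F_j=\operatorname{span}(z_1,\dots,z_j)$ for all $j$ and the forms $\bar z_j$ are linearly independent. Indeed, choose $z_j\in F_j\setminus F_{j-1}$ of least weight. If $\bar z_j$ were a combination of earlier initial forms, it would be a combination of those of the same weight. Subtracting the corresponding combination from $z_j$ would lower its weight. Call such a basis *adapted*.

For an adapted basis the monomials $\bar z^a$ are linearly independent. This gives the following fact.

$(*)$ If $P=\sum_aP_az^a\neq0$, then $\overline P=\sum P_a\bar z^a$, where the sum is over those $a$ with $P_a\ne0$ for which $z^a$ has largest weight.

**Lemma 3.** *There are a weighting, an adapted basis, indices $p\le s<q$ and $\alpha\ne\beta$, and $\xi\in K$ with $h(\xi)\ge r/(4n^4)$, such that:*

- *$\bar z_p=x_\alpha+\xi x_\beta$;*
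- *$\bar z_p$ and $\bar z_q$ span the same plane as $x_\alpha$ and $x_\beta$;*
- *the remaining $\bar z_j$ are the remaining variables.*

*Proof.* Denote the Plücker coordinates of $F_s$ by $\mathrm{pl}_I$. Given a total order on the variables, let $I$ be the set of leading variables of nonzero elements of $F_s$. By row reduction, $|I|=s$ and $\mathrm{pl}_I\ne0$. Every $I$ with $\mathrm{pl}_I\ne0$ arises in this way, by placing its variables on top.

Any two orders are joined by fewer than $n^2$ exchanges of adjacent variables. Heights are subadditive under products. So Lemma 2 gives two orders, differing by the exchange of adjacent variables $x_\alpha,x_\beta$, whose leading sets $I,I'$ satisfy
$$h(\mathrm{pl}_{I'}/\mathrm{pl}_I)\ge r/(4n^4).$$
In particular $I\ne I'$.

Choose a weighting refined by both orders whose only tie is between $x_\alpha$ and $x_\beta$. Take an adapted basis. Its initial forms are independent and homogeneous for the weighting. So, after scaling, two of them, $\bar z_p$ and $\bar z_q$ with $p<q$, span $\langle x_\alpha,x_\beta\rangle$, and the others are the remaining variables.

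By $(*)$, the sets $I,I'$ are also the leading sets of $\operatorname{span}(\bar z_1,\dots,\bar z_s)$. Since they differ, we must have $p\le s<q$, and $\bar z_p$ must involve both variables. Scale it to $x_\alpha+\xi x_\beta$. Then
$$\{I,I'\}=\{J\cup\{x_\alpha\},\ J\cup\{x_\beta\}\},\qquad J=\{\bar z_j:j\le s,\ j\ne p\}.$$
The two corresponding minors of $z_1,\dots,z_s$ are triangular when rows and columns are sorted by weight. Their diagonal products are $1$ and $\xi$. Thus $\mathrm{pl}_{I'}/\mathrm{pl}_I=\pm\xi^{\pm1}$. ∎

### 3.3. Proof of Theorem D

Put $m=2^{10}(\kappa+1)^3n^5$, and let $C=C(K,S)$ be large. We show that there are no $n$-exceptional powers of two $r_1<\dots<r_m$ with
$$r_1\ge m^{Cm},\qquad r_{k+1}\ge2m^3r_k.\tag{3}$$
This bounds the number of exceptional powers of two by $O(m\log m)$, as required.

Suppose that such $r_k$ exist. Apply §§3.1–3.2 to each $r_k$, using a separate block of variables, and add an index $k$ to all the resulting data. Put
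$$D=nr_m,\qquad d_k=D/r_k,\qquad T=\sum_kd_k\le\frac{2D}{r_1},\qquad\theta=\frac{mD}{16(\kappa+1)n^2}.$$
The $d_k$ are integers, and $d_k\ge n$. Also put
$$\bar\lambda=\sum_k\frac{d_k}n\sum_j\lambda_{kj},\qquad\Delta_k=\lambda_{k,q_k}-\lambda_{k,p_k}.$$
By Lemmas 1–3,
$$r_k/(4n)\le\Delta_k\le nr_k/8.\tag{4}$$

**Step 1: most monomials have nearly average weight.** Let $\mathcal A$ be the set of exponent vectors $a=(a_{ki})$ of monomials having degree $d_k$ in the $k$-th block of $n$ variables. Then $M:=|\mathcal A|\le n^T$.

Choose $a\in\mathcal A$ uniformly. The blocks are independent. Within a block the coordinates are exchangeable and have constant sum. Each has mean $d_k/n$ and variance $d_k(d_k+n)(n-1)/(n^2(n+1))$.

Let $t_{ki}$ be real numbers with $|t_{ki}|\le nr_k$, and let $\bar t_k$ be their average over $i$. Then $\sum t_{ki}a_{ki}$ has mean $\sum_kd_k\bar t_k$ and variance
$$\sum_k\frac{d_k(d_k+n)}{n(n+1)}\sum_i(t_{ki}-\bar t_k)^2\le2mnD^2 .$$
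By Chebyshev's inequality, it differs from its mean by more than $\theta$ with probability at most
$$\frac{2mnD^2}{\theta^2}=\frac1{2(\kappa+1)}.\tag{5}$$

**Step 2: the auxiliary polynomial.** Besides the weightings of Lemma 3, we use a grading $\tau$ of the standard variables. For $j\ne p_k,q_k$, give the variable $\bar z_{kj}$ the $\tau$-degree $\lambda_{kj}$. Give both $x_{k,\alpha_k}$ and $x_{k,\beta_k}$ the $\tau$-degree $\lambda_{k,q_k}$. By (4), the mean $\tau$-degree of a monomial is
$$\bar\lambda+\sum_k\frac{d_k\Delta_k}n\ge\bar\lambda+\frac{mD}{4n^2}.$$
Put $L_v=\theta+\sum_kd_kb_{kv}/n$ for $v\in S$, and $L_v=0$ otherwise.

We seek a nonzero $P\in\mathbb Z[x_{ki}]$, homogeneous of degree $d_k$ in block $k$, with two properties.

(i) For each $v\in S$, every monomial of $P$ written in the $v$-bases has $\sum a_{ki}c_{kiv}\le L_v$.

(ii) Every monomial of $P$ written in the standard bases has $\tau$-degree at least $\bar\lambda+mD/(4n^2)-\theta$.

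By (5), these properties amount to at most $M/2$ linear equations in the $M$ coefficients of $P$. Each standard variable is a signed sum of at most two $v$-basis variables. So the equations have integer coefficients bounded by $2^T$. Siegel's lemma gives a solution with
$$\|P\|_1\le M^22^T\le(2n)^{2T}.\tag{6}$$
In any of the $v$-bases, $P$ has integer coefficients whose absolute values sum to at most $(2n)^{3T}$.

**Step 3: expansion in the minimal bases.** Write $P=\sum_aP_ay^a$. The coefficient of $y^a$ in a $v$-basis monomial is a sum of at most $n^T$ products of the numbers $g^v_{kij}$. Property (i) and Lemma 1(c) therefore give, at every place $v$,
$$|P_a|_v\le[(2n)^{4T}]_v\;e^{L_v}\prod_{k,j}B_{kjv}^{a_{kj}}.$$
Put $\lambda\cdot a=\sum\lambda_{kj}a_{kj}$. If $P_a\ne0$, the product formula and Lemma 1(b),(c) yield
$$\lambda\cdot a\le\sum_v\sigma_vL_v+O(Tn\log n)\le\bar\lambda+\kappa\theta+O(Tn\log n).$$
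By (3), the error term is at most $\theta$. Hence every monomial $y^a$ occurring in $P$ satisfies
$$\lambda\cdot a\le\bar\lambda+(\kappa+1)\theta.\tag{7}$$

**Step 4: passing to the initial form.** Each $y_{kj}$ is a combination of $z_{k1},\dots,z_{kj}$, and $\lambda_{kj}$ is nondecreasing in $j$. So (7) also holds for every monomial $z^a$ occurring in $P$.

Take the initial form $\overline P$ for the weightings of Lemma 3, in all blocks at once. By $(*)$, every monomial $\bar z^a$ occurring in $\overline P$ satisfies (7).

In the standard variables, the terms of $\overline P$ are among those of $P$. So $\overline P$ has integer coefficients and satisfies (ii) and (6). The polynomials $\bar z^a$ are linearly independent and $\tau$-homogeneous, of $\tau$-degree
$$\lambda\cdot a+\sum_ka_{k,p_k}\Delta_k .$$
Comparing (ii) with (7), we see that every $\bar z^a$ occurring in $\overline P$ satisfies
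$$\sum_ka_{k,p_k}\Delta_k\ge\frac{mD}{4n^2}-(\kappa+2)\theta\ge\frac{mD}{8n^2}.$$
Since $\Delta_k\le nD/(8d_k)$ by (4), this gives
$$\sum_k\frac{a_{k,p_k}}{d_k}\ge\frac m{n^3}>1.\tag{8}$$

**Step 5: Roth's lemma.** Regard $\overline P$ as a polynomial in the variables other than the $x_{k,\alpha_k}$ and $x_{k,\beta_k}$, and choose a nonzero coefficient. This coefficient is homogeneous in each pair $(x_{k,\alpha_k},x_{k,\beta_k})$. Substitute $(Y_k,1)$ for the $k$-th pair.

We obtain $0\ne f\in\mathbb Z[Y_1,\dots,Y_m]$, of degree at most $d_k$ in $Y_k$, with $\|f\|_1\le(2n)^{2T}$. It is a sum of multiples of products $\prod_k(Y_k+\xi_k)^{a_{k,p_k}}$ satisfying (8). Its index at $(-\xi_1,\dots,-\xi_m)$ is therefore greater than $1$.

However, $d_k/d_{k+1}\ge2m^3$. By Lemma 3 and (3),
$$d_kh(\xi_k)\ge\frac D{4n^4}>(3m^3)^m\,\frac{6D\log 2n}{r_1}\ge(3m^3)^m\big(T+\log\|f\|_1\big).$$
Roth's lemma says that the index is less than $1$. This contradiction proves Theorem D. ∎

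## 4. Uniform non-concentration

Let $\Gamma\le\mathcal O_S^\times$ have rank at least $7$. Let $\Lambda\le\mathcal O_S$ be a $\Gamma$-invariant additive subgroup of finite index. Then $\Gamma$ acts by multiplication on the compact group $X=K_S/\Lambda$. Let $\pi:K_S\to X$ be the projection.

The vectors with bounded $\Gamma$-orbit form the subgroup
$$W=\{u\in K_S:\ u_v=0\text{ whenever }|g|_v\ne1\text{ for some }g\in\Gamma\}.$$
By Kronecker's theorem, at least one coordinate vanishes identically on $W$. So $\mathrm N=0$ on $W$, and $\pi$ is injective on $W$.

An invariant probability measure $\nu$ on $X$ lifts to a $\Gamma$-invariant measure on $K_S$, given by
$$\tilde\nu(A)=\int_X\#\big(A\cap\pi^{-1}(x)\big)\,d\nu(x).$$
Note that $\nu(\pi A)\le\tilde\nu(A)$.

**Theorem E.** *For every compact $\mathcal B\subset K_S$,*
$$\varepsilon_{\mathcal B}(\rho):=\sup_\nu\ \tilde\nu\{u\in\mathcal B\setminus W:\mathrm N(u)\le\rho\}\longrightarrow0\qquad(\rho\to0),$$
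*where the supremum is over all $\Gamma$-invariant probability measures on $X$.*

*Proof.* First consider the set where $\mathrm N=0$. It is the union of the invariant subgroups $Z_v=\{u:u_v=0\}$, $v\in S$. Since $\pi$ is injective on $Z_v$, we have $\tilde\nu(Z_v)\le1$. By Poincaré recurrence, almost every $u\in Z_v$ is recurrent under every $g\in\Gamma$. This forces $u\in W$. Thus $\tilde\nu(\{\mathrm N=0\}\setminus W)=0$.

For $r=1,2,4,\dots$ put
$$A_r=\{u\in\mathcal B:e^{-2r}<\mathrm N(u)\le e^{-r}\},\qquad\eta_r=\sup_\nu\tilde\nu(A_r).$$
It remains to prove that $\sum_r\eta_r<\infty$, since $\varepsilon_{\mathcal B}(\rho)$ is bounded by a tail of this series. The $\eta_r$ are bounded, because $\mathcal B$ is compact and $\Lambda$ is discrete. Constants below may depend on $\Gamma$ and $\mathcal B$, but not on $\nu$, $r$ or $\ell$.

For $u\in A_r$, the numbers $\log|u_v|_v$ are bounded above, and their $\sigma_v$-weighted sum exceeds $-2r$. Hence
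$$\big|\log|u_v|_v\big|\le C_1r\qquad(v\in S).\tag{9}$$
Choose multiplicatively independent $g_1,\dots,g_7\in\Gamma$. By the $S$-unit theorem, the vectors $(\log|g_i|_v)_{v\in S}$ are linearly independent over $\mathbb R$. For an integer $\ell\ge1$, let
$$Q=\{g_1^{e_1}\cdots g_7^{e_7}:0\le e_i<\ell r\}.$$
By (9), there is an integer $C_2\ge2$ such that $gA_r\subset\Omega(C_2\ell,r)$ for all $g\in Q$. If $gA_r$ meets $g'A_r$, then $|\log|g/g'|_v|\le2C_1r$ for all $v\in S$. So each point lies in at most $C_3r^7$ of the sets $gA_r$.

Suppose that $r$ is not $C_2\ell$-exceptional. Then $\tilde\nu(\Omega(C_2\ell,r))\le C_2\ell$, and invariance gives
$$(\ell r)^7\,\tilde\nu(A_r)=\sum_{g\in Q}\tilde\nu(gA_r)\le C_3r^7\cdot C_2\ell .$$
Thus $\eta_r\le C_4\ell^{-6}$.

Take $\ell=2^j$ and apply Theorem D:
$$\#\{r:\eta_r>C_42^{-6j}\}=O\big((j+1)2^{5j}\big)\qquad(j\ge0).$$
Grouping the $\eta_r$ by size, we obtain
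$$\sum_r\eta_r=O\Big(\sum_{j\ge0}(j+1)2^{5j}2^{-6j}\Big)<\infty.\qquad∎$$

**Corollary F.** *Every limit of periodic measures on $X$ gives mass zero to $\pi(W\setminus\{0\})$. Every limit of uniform measures on finite orbits whose sizes tend to infinity is non-atomic.*

*Proof.* Suppose $w\in W$ and $\pi(w)$ has finite orbit. Then $\pi(gw)=\pi(w)$ for some $g\ne1$. Injectivity gives $(g-1)w=0$, so $w=0$. Hence $\tilde\nu(W\setminus\{0\})=0$ for every periodic $\nu$.

Let $\mathcal B$ be a compact neighbourhood of $0$, and consider the open set
$$U=\{u\in\operatorname{int}\mathcal B:\mathrm N(u)<\rho\}.$$
For periodic $\nu$, Theorem E gives
$$\nu\big(\pi(U\setminus\{0\})\big)\le\varepsilon_{\mathcal B}(\rho).\tag{10}$$
Since $\pi$ is an open map, (10) also holds for limits of periodic measures. The set $U$ contains $W\cap\operatorname{int}\mathcal B$. Letting $\rho\to0$ and then enlarging $\mathcal B$ proves the first assertion.

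Now let $\nu_j\to\nu$, where $\nu_j$ is uniform on an orbit of size $N_j\to\infty$. Let $\nu_j'$ and $\nu'$ be the laws of $x-y$ under $\nu_j\times\nu_j$ and $\nu\times\nu$. Then $\nu_j'\to\nu'$, and $\nu_j'$ is periodic with mass $1/N_j$ at $0$. By (10),
$$\nu'(\{0\})\le\nu'(\pi U)\le\liminf_j\nu_j'(\pi U)\le\varepsilon_{\mathcal B}(\rho).$$
Letting $\rho\to0$ gives $\sum_x\nu(\{x\})^2=\nu'(\{0\})=0$. ∎

## 5. Proofs of Theorems A, B and C

### An example

This is a higher-rank version of the partially hyperbolic example discussed in [LV, Question 3].

Let $t=2\cos(\pi/16)$. The field $F=\mathbb Q(t)$ is totally real of degree $8$, and $t$ is the only one of its conjugates that exceeds $7/4$. Hence
$$K=F\big(\sqrt{7-4t}\,\big)\subset\mathbb C$$
has degree $16$, with $14$ real places and one complex place.

The unit groups of $K$ and $F$ have ranks $14$ and $7$. So the kernel of the relative norm on units contains a subgroup $\Gamma\cong\mathbb Z^7$. The nontrivial automorphism of $K/F$ is complex conjugation, so $|g|=1$ for all $g\in\Gamma$.

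The field $\mathbb Q(\Gamma)$ is non-real and has unit rank at least $7$. Its degree is therefore at least $9$, and it equals $K$. Thus $\Gamma$ acts on $\mathcal O_K\cong\mathbb Z^{16}$, irreducibly over $\mathbb Q$, and $W\ne0$. This supplies the examples in Theorems A and B.

### Proof of Theorem B

By irreducibility, $K=\mathbb Q[\Gamma]$ is a field and $\mathbb Q^k$ is one-dimensional over it. The elements of $\Gamma$ are units of $\mathcal O_K$. After scaling, $\mathbb Z^k$ is identified with a $\Gamma$-invariant subgroup $\Lambda\le\mathcal O_K$ of finite index. Apply Corollary F with $S$ the set of archimedean places.

If $W\ne0$, the closure of a nonzero orbit in $W$ is compact and avoids $0$. It carries an invariant probability measure. The image of this measure in $\mathbb T^k$ is not a limit of periodic measures. ∎

### Proof of Theorem A

**The almost representations.** Let $C_q\subset\mathbb C$ be the group of $q$-th roots of unity. Rounding each element of a basis of $\Gamma$ to a nearest point of $C_q$ defines a homomorphism $g\mapsto g_q\in C_q$, with $|g_q-g|=O_g(1/q)$. On $\ell^2(C_q)$ define
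$$M_q(z)\delta_\zeta=\mathbf e(\operatorname{Re}(\bar\zeta z))\,\delta_\zeta,\qquad R_q(g)\delta_\zeta=\delta_{g_q\zeta},\qquad\varphi_q(z,g)=M_q(z)R_q(g).$$
Here $M_q$ is a representation of $(\mathbb C,+)$ and $R_q$ is a representation of $\Gamma$. Moreover,
$$R_q(g)M_q(z)R_q(g)^{-1}=M_q(g_qz),\qquad\|M_q(g_qz)-M_q(gz)\|_{\rm op}\le2\pi|z|\,|g_q-g|.$$
This proves assertion 1.

**The limiting measure.** Let $S$ be the set of archimedean places. The trace pairing identifies the dual group of $\mathcal O_K$ with $K_S/\mathfrak D^{-1}$, where $\mathfrak D$ is the different. After scaling by an integer, this is a space $X$ as in Section 4.

For $|\zeta|=1$, the character $z\mapsto\mathbf e(\operatorname{Re}(\bar\zeta z))$ is represented by a nonzero vector supported at the place given by $K\subset\mathbb C$. Such a vector lies in $W$. Let $\mu$ be the law of this character when $\zeta$ is uniform on the unit circle. Then
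$$\mu\big(\pi(W\setminus\{0\})\big)=1,\qquad q^{-1}\operatorname{Tr}\varphi_q(z,1)\longrightarrow\int\chi(z)\,d\mu(\chi).\tag{11}$$

**No nearby representations.** Suppose that representations $\psi_q$ as in assertion 2 exist, with $N_q\le Cq$. Let $\Pi_\chi$ be the projection onto the $\chi$-eigenspace of $\psi_q|_{\mathcal O_K}$. Let $P_q$ be the projection onto the first $q$ coordinates. Define probability measures on $X$ by
$$\nu_q(\{\chi\})=N_q^{-1}\operatorname{Tr}\Pi_\chi,\qquad\mu_q(\{\chi\})=q^{-1}\operatorname{Tr}(P_q\Pi_\chi P_q).$$
Then $\mu_q\le C\nu_q$. The measure $\nu_q$ is periodic, because $\psi_q(\Gamma)$ permutes the eigenspaces.

The Fourier coefficient of $\mu_q$ at $z$ is $q^{-1}\operatorname{Tr}\psi_q'(z,1)$. Since $|q^{-1}\operatorname{Tr}A|\le\|A\|_{\rm HS}$, (11) gives $\mu_q\to\mu$. Any limit point $\nu$ of the $\nu_q$ therefore satisfies $\mu\le C\nu$. So $\nu$ gives mass at least $1/C$ to $\pi(W\setminus\{0\})$, contradicting Corollary F. ∎

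### Proof of Theorem C

Put $a=a_1\cdots a_7$. Take $K=\mathbb Q$, let $S$ consist of $\infty$ and the primes dividing $a$, and let $\Gamma=\langle a_1,\dots,a_7\rangle$. Then $W=0$.

The solenoid $X=\mathbb Q_S/\mathbb Z[1/a]$ is the inverse limit of $\mathbb T$ under $\times a$. Its projection to $\mathbb T$ is the quotient by $\prod_{p\mid a}\mathbb Z_p$. Each $\nu\in\mathcal M$ has a unique $\times a$-invariant lift to $X$. By uniqueness, this lift is $\Gamma$-invariant.

For $\rho<1/2$, the preimage in $X$ of $\{0<\|x\|\le\rho\}$ is the image of
$$\{0<|u_\infty|\le\rho\}\times\prod_{p\mid a}\mathbb Z_p .$$
This set avoids $W$, lies in a fixed compact set, and has $\mathrm N\le\rho$. So Theorem E gives
$$\sup_{\nu\in\mathcal M}\nu\{0<\|x\|\le\rho\}\to0 .$$
The law of $x-y$ under $\nu\times\nu$ again belongs to $\mathcal M$. This proves the main assertion.

It follows that $I(\nu)=\sum_x\nu(\{x\})^2$ is the uniform limit on $\mathcal M$, as $\rho\to0$, of the continuous functions
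$$\nu\mapsto\iint\max(0,1-\|x-y\|/\rho)\,d\nu(x)\,d\nu(y).$$
So $I$ is continuous on $\mathcal M$, which gives assertion 1.

Suppose that an ergodic $\nu$ has an atom. Its atoms of maximal mass form a finite set, which each $\times a_i$ permutes. By ergodicity, $\nu$ is uniform on this set. Thus on ergodic measures, and hence on their closure, $I$ takes values in $\{0\}\cup\{1/N:N\ge1\}$. But $I(t\delta_0+(1-t)\mathrm{Leb})=t^2$ for all $t\in[0,1]$. This proves assertion 2.

If assertion 3 failed, there would be uniform measures $\nu_j$ on sets $b_jH_j/q_j$, with $q_j\to\infty$ and $|\hat\nu_j(1)|\to1$. Any limit point would be a point mass. Since $|H_j|\ge\log q_j/\log a_1\to\infty$, this contradicts assertion 1. ∎
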